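\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\tY}{{\widetilde Y}}
\def\cn{\mbox{\rm cr}}
\def\ocn{\mbox{\rm ocr}}

\renewenvironment{proof}
{{\bf Proof:}}{\hspace*{\fill}$\Box$\par\vspace{1mm}}

\title{Bounded-degree complexes with quadratic crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
The \emph{crossing number} of a $d$-dimensional simplicial complex $X$ is the minimum, over all continuous maps $X\to\RR^{2d}$, of the number of pairs of disjoint $d$-faces whose images meet. In complete complexes and in thick spherical buildings, a constant fraction of all pairs must cross. A question going back to Gromov asks whether this can happen in arbitrarily large complexes of bounded degree.

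We show that it can, in every dimension. We construct $d$-dimensional complexes of bounded degree in which every continuous map to $\RR^{2d}$ makes at least a $2^{-O(d\log d)}$-fraction of all pairs of $d$-faces cross. The same bound holds for the odd crossing number.
\end{abstract}

\section{Introduction}

Let $X$ be a finite $d$-dimensional simplicial complex, and write $|X|$ for the number of its $d$-faces. A \emph{drawing} of $X$ is a continuous map $f:X\to\RR^{2d}$. Two $d$-faces \emph{cross} if they have no common vertex and their images intersect. The \emph{crossing number} $\cn(X)$ is the least number of crossing pairs in a drawing of $X$. For $d=1$, this is the independent pair-crossing number of a graph.

By the theorem of van Kampen and Flores (see \cite{M}), the complete $d$-dimensional complex on $2d+3$ vertices has a crossing in every drawing. Averaging shows that in larger complete complexes a constant fraction of all pairs of $d$-faces cross. In the other direction, every $X$ satisfies
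\begin{equation}\label{upper}
\cn(X)\leq 2^{-2d-1}{|X|\choose 2}.
\end{equation}
Indeed, following Moon \cite{Mo}, map the vertices to random points of the sphere $S^{2d}$ and the faces to spherical simplices. The $2d+2$ vertices of two disjoint $d$-faces satisfy a unique linear dependence, whose signs are uniformly random, and two of the $2^{2d+2}$ sign patterns give a crossing. For complete graphs, (\ref{upper}) is asymptotically tight, by the recent proof of the Harary--Hill conjecture \cite{O1} and its extension by Schaefer and \v{S}tefankovi\v{c} \cite{SS}.

The \emph{degree} of $X$ is the largest number of $d$-faces containing a vertex. Expander graphs of bounded degree have quadratic crossing number. This follows from the planar separator theorem when crossing points are counted \cite{L}, and from Lee's separator theorem for string graphs \cite{Lee} when crossing pairs are counted. No such route is available for $d\geq2$, and the following question goes back to Gromov \cite{G}; see also \cite{WW,W}. \emph{Are there arbitrarily large $d$-dimensional complexes of bounded degree with $\cn(X)=\Omega(|X|^2)$?}

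Several partial results are known. For affine drawings, crossing numbers of expanding complexes were studied by Gundert \cite{Gu}, and those of random complexes by Hubard, Ndiaye, and Sol\'e-Pi \cite{HNS}. For continuous drawings, Wagner and Wild \cite{WW} proved a quadratic lower bound for sufficiently thick spherical buildings, whose degrees are unbounded. The companion question of Gromov, on points covered by many faces under maps to $\RR^d$, was answered by Fox et al.~\cite{FGLNP} for affine maps, and by Kaufman, Kazhdan, and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK} for continuous maps. Coboundary expanders of bounded degree are now known in every dimension \cite{O2}. However, the criterion of Wagner and Wild asks for expansion of the join $X*X$, which never has bounded degree.

We answer the question affirmatively, with an explicit constant. Throughout, let
$$c_d=(2d+2)^{-10(d+1)}.$$

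\begin{theorem}\label{main}
For every $d\geq1$ there is a $\Delta$ such that there are arbitrarily large $d$-dimensional simplicial complexes $X$ of degree at most $\Delta$ with
$$\cn(X)\geq c_d{|X|\choose 2}.$$
\end{theorem}

Call a drawing \emph{generic} if it is linear on the simplices of some subdivision of $X$, and the coordinates of the images of the vertices of this subdivision are algebraically independent. Then disjoint faces whose dimensions add up to less than $2d$ have disjoint images, and disjoint $d$-faces meet transversally in finitely many points. If this number is odd, the two faces form an \emph{odd pair}. The \emph{odd crossing number} $\ocn(X)$ is the least number of odd pairs in a generic drawing. By compactness, every drawing can be made generic without creating a new crossing pair, so $\cn(X)\geq\ocn(X)$. Hence Theorem \ref{main} follows from the next statement.

\begin{theorem}\label{odd}
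The complexes in Theorem \ref{main} can be chosen so that $\ocn(X)\geq c_d{|X|\choose2}$.
\end{theorem}

\noindent For $d=1$, this gives $n$-vertex graphs of bounded degree with independent odd crossing number $\Omega(n^2)$. The known lower bounds for general expanders lose logarithmic factors \cite{KM,W}.

Our blow-up step adapts an argument that Fox, Pach, and Suk \cite{FPS} devised for the rectilinear crossing number. They work with weighted graphs, use regularity lemmas to find parts such that the crossings between almost all tuples of parts are predictable, and pass between weighted and unweighted graphs by blowing up and averaging over transversals. Their regularity lemma for point sets has no counterpart for continuous maps. We build parts into the complex, in such a way that \emph{every} relation on pairs of faces is evenly spread over almost all pairs of parts. The exceptional pairs cannot simply be charged to an error term, since the lower bound is topological. Instead, we construct an antipodal sphere that avoids them.

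\medskip

\noindent\textbf{Organization.} Section \ref{blow} reduces the problem to weighted complexes. Section \ref{boxes} defines our weighted complex and proves its regularity property. In Section \ref{avoid} we construct the sphere, and in Section \ref{final} we combine these tools to prove Theorem \ref{odd}.

All maps are continuous. The \emph{density} of a subset of a finite set is its uniform measure.

\section{Weighted complexes and blow-ups}\label{blow}

Let $H$ be a $d$-dimensional complex with a positive integer weight $w(e)$ on each $d$-face, and let $w(H)$ be the total weight. We define $\ocn(H,w)$ as the minimum, over all generic drawings, of the sum of $w(e)w(e')$ over the odd pairs $\{e,e'\}$. The following lemma removes the weights. It is a variant of the blow-up lemma in \cite{FPS}, in which linear equations thin out the blown-up faces.

\begin{lemma}\label{blowup}
Suppose that $H$ has degree at most $\Delta_0$ and weights at most $w_0$. Then there is a $d$-dimensional complex $X$ of degree $O(1)$ with $|X|\geq|H|$ and
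$$\frac{\ocn(X)}{|X|^2}\geq\frac{\ocn(H,w)}{w(H)^2}-O\left(\frac1{|H|}\right).$$
The implied constants depend only on $d$, $\Delta_0$, and $w_0$.
\end{lemma}

\begin{proof}
Let $g=w_0!$ and $a=g^{\Delta_0}$. For each $d$-face $e$, let $G_e$ be the cyclic group of order $g/w(e)$. Replace each vertex $v$ by its own copy $A_v$ of $\prod_{e\ni v}G_e\times[a_v]$, where the integer $a_v$ is chosen so that $|A_v|=a$. For $\alpha\in A_v$, let $\alpha(e)$ be its coordinate in $G_e$. Let $X_e$ be the set of transversals $\{\alpha_v:v\in e\}$, with $\alpha_v\in A_v$, such that
\begin{equation}\label{sum}
\sum_{v\in e}\alpha_v(e)=0.
\end{equation}
The union of the sets $X_e$ generates a complex $X$ of degree at most $\Delta_0a^d$. Since $|X_e|=a^{d+1}w(e)/g$, we have $|X|\geq|H|$ and $|X_e|/|X|=w(e)/w(H)$.

Choose $(\alpha_v)_{v\in V(H)}$ uniformly among the tuples satisfying (\ref{sum}) for every $e$. This gives a random copy in $X$ of the $d$-faces of $H$. Different equations involve different coordinates, and any $d$ of the $d+1$ terms of one equation are independent and uniform. Therefore, the copy of $e$ is uniform in $X_e$. Moreover, if no $d$-face of $H$ meets both $e$ and $e'$, then their copies are independent. Only $O(|H|)$ pairs $\{e,e'\}$ violate this condition.

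Now restrict an optimal generic drawing of $X$ to the random copy, and extend it generically to any remaining faces of $H$. The expected weight of the odd pairs is at most $w(H)^2\ocn(X)/|X|^2+O(|H|)$. Since $w(H)\geq|H|$, the lemma follows.
\end{proof}

\section{Boxes and a regularity lemma}\label{boxes}

Let $p_1,\ldots,p_r$ be distinct odd primes, and let $T_i$ be the $(p_i+1)$-regular tree, properly colored with $0$ and $1$. Let $\Gamma$ be a group of automorphisms of $T_1\times\cdots\times T_r$ that preserves each factor and its coloring, and acts freely with finite quotient $Q$. We call the $r$-dimensional cubes of $Q$ \emph{boxes}, and denote their set by $\cB$. The colors index the corners of a box $B$ as $B(z)$, $z\in\{0,1\}^r$, and these corners are distinct vertices of $Q$. For $i\in[r]$ and $b\in\{0,1\}$, let $B_{i,b}$ be the facet of $B$ on which the $i$th color is $b$. Let $Q_i$ be the $(p_i+1)$-regular bipartite multigraph on these facets in which each box $B$ is an edge from $B_{i,0}$ to $B_{i,1}$.

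We use the Ramanujan cubical complexes of Jordan and Livn\'e.

\begin{theorem}[{\cite[Section 3]{JL}}]\label{JL}
For any distinct odd primes $p_1,\ldots,p_r$, there are groups $\Gamma$ as above, with $|\cB|$ arbitrarily large, such that every $Q_i$ is connected and its eigenvalues other than $\pm(p_i+1)$ have absolute value at most $2\sqrt{p_i}$.
\end{theorem}

\noindent These groups are congruence subgroups of the norm-one group of a definite quaternion algebra over $\mathbb Q$. Connectivity comes from strong approximation. The eigenvalue bound is the Ramanujan--Petersson bound in weight two over $\mathbb Q$, which is a theorem.

Put $\lambda_i=2/\sqrt{p_i}$, and let $B$ be a uniformly random box. By Theorem \ref{JL}, if $\varphi$ depends only on $B_{i,0}$ and $\psi$ depends only on $B_{i,1}$, then
\begin{equation}\label{mix}
|\EE\,\varphi\psi-\EE\varphi\,\EE\psi|\leq\lambda_i\|\varphi\|_2\|\psi\|_2.
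\end{equation}

From now on, $m=2d+2$ and $r=m+k$. The first $m$ directions will be used to move between boxes, and the last $k$ to sample inside a box. Accordingly, we write corners as $B(b,x)$, with $b\in\{0,1\}^m$ and $x\in\{0,1\}^k$.

A \emph{pattern} is a sequence $\mathbf b=(b_0,\ldots,b_d)$ in $\{0,1\}^m$ with $b_0\leq\cdots\leq b_d$ coordinatewise. The number of patterns is $P=(d+2)^m$. For a box $B$, a pattern $\mathbf b$, and a sequence $\mathbf x=(x_0,\ldots,x_d)$ in $\{0,1\}^k$, let
$$e(B,\mathbf b,\mathbf x)=\{B(b_0,x_0),\ldots,B(b_d,x_d)\}.$$
Let $H$ be the complex generated by those of these sets that have $d+1$ elements. The weight $w(e)$ is the number of triples $(B,\mathbf b,\mathbf x)$ that produce $e$, and $\nu(e)$ is the probability that a uniformly random triple produces $e$. Thus $\nu(e)\leq w(e)/w(H)$. Every vertex lies in $\prod_i(p_i+1)$ boxes, so the degree and the weights of $H$ are bounded independently of $\Gamma$.

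Let $\cC$ be any set of ordered pairs of $d$-faces of $H$. For boxes $B,B'$ and patterns $\mathbf b,\mathbf b'$, define
$$\varphi_{\mathbf b,\mathbf b'}(B,B')=\Pr_{\mathbf x,\mathbf x'}\left[\big(e(B,\mathbf b,\mathbf x),\,e(B',\mathbf b',\mathbf x')\big)\in\cC\right].$$
The pair $(B,B')$ is \emph{$\varepsilon$-regular} for $\cC$ if $\varphi_{\mathbf b,\mathbf b'}(B,B')\leq P^2(\nu\times\nu)(\cC)+\varepsilon$ for all $\mathbf b$ and $\mathbf b'$. The next lemma loosely resembles the regularity lemmas used in \cite{FPS}. Families of small sets that sample a bounded-degree hypergraph also appear in \cite{FGLNP}.

\begin{lemma}\label{regular}
Let $\varepsilon,\beta>0$. If $k$ and $p_{m+1},\ldots,p_{m+k}$ are sufficiently large in terms of $d$, $\varepsilon$, and $\beta$, then for every $\cC$, the set of pairs of boxes that are not $\varepsilon$-regular has density at most $\beta$.
\end{lemma}

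\begin{proof}
Fix $\mathbf b$ and $\mathbf b'$, and let $B,B'$ be independent random boxes. The average of $\EE\varphi_{\mathbf b,\mathbf b'}$ over all pairs of patterns is $(\nu\times\nu)(\cC)$. Hence $\EE\varphi_{\mathbf b,\mathbf b'}\leq P^2(\nu\times\nu)(\cC)$.

Let $\chi_{\mathbf x,\mathbf x'}(B,B')$ be the indicator of the event defining $\varphi_{\mathbf b,\mathbf b'}$. The variance of $\varphi_{\mathbf b,\mathbf b'}$ is the average covariance of $\chi_{\mathbf x,\mathbf x'}$ and $\chi_{\mathbf y,\mathbf y'}$, over independent uniform $\mathbf x,\mathbf x',\mathbf y,\mathbf y'$. Say that a direction $i>m$ \emph{separates} $\mathbf x$ from $\mathbf y$ if in this direction all $x_j$ are $0$ and all $y_j$ are $1$. The probability that there is no such direction is $(1-4^{-d-1})^k$.

Suppose that $i$ separates $\mathbf x$ from $\mathbf y$, and $i'$ separates $\mathbf x'$ from $\mathbf y'$. Then $\chi_{\mathbf x,\mathbf x'}$ depends only on $(B_{i,0},B'_{i',0})$, and $\chi_{\mathbf y,\mathbf y'}$ only on $(B_{i,1},B'_{i',1})$. The second singular value of a tensor product of two averaging operators is the larger of their second singular values. So by (\ref{mix}), the covariance is at most $\lambda=\max_{i>m}\lambda_i$. Therefore,
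$${\rm Var}\,\varphi_{\mathbf b,\mathbf b'}\leq\lambda+2(1-4^{-d-1})^k.$$
For large $k$ and large primes, this is at most $\beta\varepsilon^2/P^2$. Chebyshev's inequality and a union bound over the $P^2$ pairs of patterns finish the proof.
\end{proof}

\section{Avoiding the irregular pairs}\label{avoid}

We now regard boxes as $m$-dimensional cubes. Let $\mathcal N$ be the discrete set of tuples consisting of one edge from each of $T_{m+1},\ldots,T_{m+k}$, and put
$$Y=\Gamma\backslash(T_1\times\cdots\times T_m\times\mathcal N).$$
The $m$-cells of $Y$ are the boxes, and each vertex of $Y$ stands for a $k$-dimensional cube of $Q$. Since $Q_1$ is connected, so is $Y$. Its universal cover is $\tY=T_1\times\cdots\times T_m$, which is contractible.

Every cell of $Y$ has a \emph{type} $t\in\{0,1,*\}^m$, which records its color in each direction in which it is constant. A box $B$ has exactly one face $B_t$ of type $t$. In this section a \emph{facet} is an $(m-1)$-cell, that is, a cell $B_{i,b}$ with $i\leq m$. For $Z\subset\cB$, let $\tY(Z)$ be the union of all lifts of the closed boxes that are \emph{not} in $Z$.

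The next lemma says that deleting a few boxes does little harm to the connectivity of $\tY$. Its proof is a homotopical version of the local minimality argument of \cite{KKL,EK}, which was carried out for cubical complexes in \cite{DELLM,DLV}. The local moves are random cones, as in \cite{G}.

\begin{lemma}\label{fill}
Suppose that $p_1,\ldots,p_m$ are sufficiently large in terms of $m$. There are $\beta_0,C>0$, depending only on $m$ and $p_1,\ldots,p_m$, with the following property. Every $Z\subset\cB$ of density at most $\beta_0$ is contained in a set $Z^+$ with $|Z^+|\leq C|Z|$ such that, for $1\leq j\leq m-1$, every map $S^{j-1}\to\tY(Z^+)$ extends to a map $D^j\to\tY(Z)$.
\end{lemma}

\begin{proof}
For a set $F$ of facets, let $z_{i,b}(B)$ be the indicator of $B_{i,b}\in F$, and put $\|F\|=\sum_{i,b}\EE z_{i,b}$. Let $\tY[F]$ be the union of the lifts of the closed facets not in $F$. Thus $\tY[\emptyset]$ is the $(m-1)$-skeleton of $\tY$. We start with the set $F_0$ of facets all of whose boxes lie in $Z$. Then $\tY[F_0]\subset\tY(Z)$ and $\|F_0\|\leq2m|Z|/|\cB|$. We will shrink $F_0$ to the empty set by local moves.

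\smallskip
\noindent\emph{A local move.} Let $s$ be a cell of type $t$ such that $J=\{i:t_i\neq*\}$ is nonempty, and let $\tilde s$ be a lift of $s$. A box containing $\tilde s$ is specified by choosing, for each $i\in J$, an edge of $T_i$ at the $i$th coordinate of $\tilde s$. Fix one such box $a=(a_i)_{i\in J}$.

A cell $\sigma\supset\tilde s$ of dimension less than $m$ is specified by edges $u_i$, $i\in I$, where $I\subsetneq J$. Consider the boxes containing $\tilde s$ whose $i$th edge is $u_i$ or $a_i$ for $i\in I$, and is $a_i$ for $i\in J\setminus I$. There are at most $2^{m-1}$ of them, and their union is a product of $m$ intervals. Let $R(\sigma)$ be the union of those facets of these boxes that do not contain $\tilde s$.

Then $R(\sigma)$ consists of all sides of this product, except that the side containing $\tilde s$ is omitted in each direction $i\in J$ in which the interval is a single edge. There is at least one such direction, and sliding along it retracts $R(\sigma)$ onto the opposite side. So $R(\sigma)$ is contractible. It contains $R(\sigma')$ for every face $\sigma'\supset\tilde s$ of $\sigma$, as well as every face of $\sigma$ that does not contain $\tilde s$.

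We use the translates of $a$ at the other lifts of $s$, noting that no cell contains two of these lifts. By induction on dimension, we obtain a map $h:\tY[\emptyset]\to\tY[\emptyset]$ that is the identity on the cells containing no lift of $s$, and satisfies $h(\sigma)\subset R(\sigma)$ for all other cells $\sigma$. Given $F$, define $F'$ as follows. A facet $\sigma\supset s$ belongs to $F'$ if and only if $R(\sigma)$ contains a lift of a member of $F$. On all other facets, $F'$ agrees with $F$. Then
\begin{equation}\label{move}
h(\tY[F'])\subset\tY[F].
\end{equation}

\noindent\emph{When a move helps.} Define the following functions of the cell $B_t$:
$$\rho_t=\sum_{i\in J}\EE[z_{i,t_i}\mid B_t],\qquad\theta_t=\sum_{(i,b):\,t_i\neq b}\EE[z_{i,b}\mid B_t].$$
They count the facets in $F$ of a random box containing $B_t$ that do, respectively do not, contain $B_t$. Choose $a$ at random, and independently choose a random facet $\sigma\supset s$ of a given type. Each box used to define $R(\sigma)$ is then uniform among the boxes containing $s$. Hence $\sigma\in F'$ with probability at most $2^{m-1}\theta_t(s)$. With $K=m2^{m-1}$, the expectation of $\|F'\|-\|F\|$ is therefore at most
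$$\Pr[B_t=s]\,\big(K\theta_t(s)-\rho_t(s)\big).$$

Starting from $F_0$, we perform moves that decrease $\|F\|$ for as long as possible. Each of them decreases it by at least $1/|\cB|$, so we stop after at most $2m|Z|$ moves. The final set $F$ satisfies $\rho_t\leq K\theta_t$ everywhere, for all $t\neq(*,\ldots,*)$.

\smallskip
\noindent\emph{The final set is empty.} Let $t_i=*$, and let $t'$ be obtained from $t$ by setting the $i$th entry to $b$. Given $B_{t'}$, the cell $B_t$ is determined by the edge chosen in direction $i$, and $B_{i,b}$ by the edges chosen in the directions of $J$. These choices are independent, so $\EE[z_{i,b}\mid B_t]=\EE[z_{i,b}\mid B_{t'}]\leq\rho_{t'}$. Writing $\omega_t=\sum_{l\in J}\EE[z_{l,1-t_l}\mid B_t]$, we get
$$\rho_t\leq K\Big(\omega_t+\sum_{t'}\rho_{t'}\Big),$$
where $t'$ ranges over the types obtained from $t$ by fixing one more entry. For the type $t$ of the facet $B_{i,b}$ we have $\rho_t=z_{i,b}$. Iterating, we obtain
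$$z_{i,b}\leq K_1\sum_{t:\,t_i=b}\omega_t,$$
with $K_1$ depending only on $m$.

Multiply this inequality by $z_{i,b}$ and take expectations. Let $\lambda=\max_{l\leq m}\lambda_l$. Since $\EE[z_{i,b}\mid B_t]$ depends only on $B_{l,t_l}$ for each $l\in J$, inequality (\ref{mix}) bounds every term on the right by
$$\EE\big[z_{i,b}\,\EE[z_{l,1-t_l}\mid B_t]\big]=\EE\big[\EE[z_{i,b}\mid B_t]\,z_{l,1-t_l}\big]\leq\|F\|^2+\lambda\|F\|.$$
Summing over $(i,b)$ gives $\|F\|\leq K_2(\|F\|^2+\lambda\|F\|)$, with $K_2$ depending only on $m$. If $\lambda\leq1/(3K_2)$ and $\beta_0=1/(6mK_2)$, then $\|F\|\leq\|F_0\|\leq1/(3K_2)$, and so $F=\emptyset$.

\smallskip
By (\ref{move}), the maps of all moves compose to a map $h^*:\tY[\emptyset]\to\tY[F_0]\subset\tY(Z)$. Let $Z^+$ consist of $Z$ and all boxes containing a cell $s$ at which a move was made. Then $|Z^+|\leq C|Z|$ with $C=1+2m\prod_{i\leq m}(p_i+1)$, and $h^*$ is the identity on the $(m-1)$-skeleton of $\tY(Z^+)$. A map $S^{j-1}\to\tY(Z^+)$ is homotopic within $\tY(Z^+)$ to a map into this skeleton. As $\tY$ is contractible and $j\leq m-1$, the latter map extends to a disk in $\tY[\emptyset]$. Composing with $h^*$ gives the required extension.
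\end{proof}

We need the same statement for pairs of boxes. For $\cZ\subset\cB\times\cB$, let $\Pi(\cZ)\subset\tY\times\tY$ be the union of the lifts of the products $B\times B'$ with $(B,B')\notin\cZ$. We call $\cZ$ \emph{symmetric} if it is invariant under exchanging the two boxes. In the rest of this section, $p_1,\ldots,p_m$ are as in Lemma \ref{fill}, and implied constants depend only on them and on $m$.

\begin{lemma}\label{pairs}
If $\cZ$ has density at most $\beta$, and $\beta$ is sufficiently small, then $\cZ$ is contained in a symmetric set $\cZ^+$ of density $O(\sqrt\beta)$ such that, for $1\leq j\leq m-1$, every map $S^{j-1}\to\Pi(\cZ^+)$ extends to a map $D^j\to\Pi(\cZ)$.
\end{lemma}

\begin{proof}
Let $\cZ_B=\{B':(B,B')\in\cZ\}$. Call $B$ \emph{light} if $\cZ_B$ has density at most $\sqrt\beta$. The set $U$ of the remaining boxes has density at most $\sqrt\beta$. Write $B_1\sim B$ if $B_1$ and $B$ are light and have a common vertex in $Y$. Each $B$ has $O(1)$ such neighbors, including itself. For light $B$, define
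$$W_0(B)=\bigcup_{B_1\sim B}\cZ_{B_1},\qquad W_{i+1}(B)=\bigcup_{B_1\sim B}W_i(B_1)^+\quad(0\leq i<m).$$
These sets increase with $i$ and have density $O(\sqrt\beta)$, so Lemma \ref{fill} applies to them when $\beta$ is small. Let $\cZ^+$ be the smallest symmetric set that contains $\cZ$, $U^+\times\cB$, and all pairs $(B,B')$ with $B$ light and $B'\in W_m(B)$.

Let $(\gamma,\gamma'):S^{j-1}\to\Pi(\cZ^+)$. Since $\gamma$ takes values in $\tY(U^+)$, it extends to $\gamma:D^j\to\tY(U)$. Triangulate $D^j$ so finely that, for every closed simplex $\tau$, the projection of $\gamma(\tau)$ lies in the open star of a vertex of $Y$. All boxes meeting this projection then contain that vertex. Choose a light one, $B_\tau$. If $\tau'\subset\tau$, then $B_{\tau'}\sim B_\tau$.

We extend $\gamma'$ by induction on $l=\dim\tau$, so that
\begin{equation}\label{nest}
\gamma'(\tau)\subset\tY\big(W_{m-1-l}(B_\tau)\big).
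\end{equation}
This already holds on the boundary sphere. Indeed, if $\xi\in\tau\subset S^{j-1}$, then $(\gamma(\xi),\gamma'(\xi))$ lies over a product $B\times B'$ with $(B,B')\notin\cZ^+$. Here $B\sim B_\tau$, and $B'\notin W_m(B)\supset W_{m-1}(B_\tau)$. At an interior vertex, we choose any point allowed by (\ref{nest}). For any other simplex $\tau$ and each facet $\tau'$ of $\tau$, we have $W_{m-l}(B_{\tau'})\supset W_{m-1-l}(B_\tau)^+$. So Lemma \ref{fill} extends $\gamma'$ from $\partial\tau$ to $\tau$ as required.

Finally, let $\xi\in\tau$. The point $\gamma(\xi)$ lies over a light box $B\sim B_\tau$, and by (\ref{nest}) the point $\gamma'(\xi)$ lies over a box outside $W_0(B_\tau)\supset\cZ_B$. Hence $(\gamma(\xi),\gamma'(\xi))\in\Pi(\cZ)$.
\end{proof}

\begin{lemma}\label{sphere}
There is a $\beta>0$, depending only on $m$ and $p_1,\ldots,p_m$, such that for every symmetric $\cZ$ of density at most $\beta$ there is a map $\gamma:S^{m-1}\to\tY$ with
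$$(\gamma(\xi),\gamma(-\xi))\in\Pi(\cZ)\quad\mbox{for all }\xi\in S^{m-1}.$$
\end{lemma}

\begin{proof}
Put $\cZ_0=\cZ$ and $\cZ_{i+1}=\cZ_i^+$. For small $\beta$, the sets $\cZ_0,\ldots,\cZ_{m-1}$ are defined and have density less than $1$. We construct maps $S^j\to\Pi(\cZ_{m-1-j})$ that turn the antipodal map into the exchange of the two factors. For $j=0$, take any point and its mirror image. Given the map on the equator $S^{j-1}$, extend it to the upper hemisphere by Lemma \ref{pairs}, and to the lower hemisphere by symmetry. The first coordinate of the map on $S^{m-1}$ is $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{odd}}\label{final}

\noindent\textbf{The construction.} Recall that $m=2d+2$, and write $c=c_d=m^{-5m}$.

\begin{enumerate}
\item Choose $p_1,\ldots,p_m$ as in Lemma \ref{fill}, and let $\beta$ be given by Lemma \ref{sphere}.

\item Choose $k$ and $p_{m+1},\ldots,p_{m+k}$ as in Lemma \ref{regular}, for this $\beta$ and $\varepsilon=c$. We also require $m^22^{-k}\leq m^{-2m}$.

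\item Take $\Gamma$ from Theorem \ref{JL} with $|\cB|$ large, and form the weighted complex $(H,w)$ of Section \ref{boxes}.

\item Let $X$ be the complex obtained from $(H,w)$ by Lemma \ref{blowup}.
\end{enumerate}

\noindent The degree of $X$ is bounded in terms of $d$, and $|X|\to\infty$ as $|\cB|\to\infty$.

Fix a generic drawing $f$ of $H$. Let $\cC$ be the set of ordered pairs of $d$-faces that share a vertex or form an odd pair. We claim that
\begin{equation}\label{claim}
(\nu\times\nu)(\cC)>2c.
\end{equation}
The pairs sharing a vertex contribute $O(1/|H|)$, and $\nu(e)\leq w(e)/w(H)$. So (\ref{claim}) implies $\ocn(H,w)\geq(c-o(1))w(H)^2$. By Lemma \ref{blowup}, we then have $\ocn(X)\geq(c-o(1))|X|^2\geq c{|X|\choose2}$ for large $|\cB|$, as desired.

Suppose that (\ref{claim}) fails. Let $\cZ$ be the set of pairs of boxes that are not $c$-regular for $\cC$. It is symmetric, and by Lemma \ref{regular} it has density at most $\beta$. Let $\gamma$ be given by Lemma \ref{sphere}. Since $P\leq m^m$, every $(B,B')\notin\cZ$ satisfies
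\begin{equation}\label{small}
\varphi_{\mathbf b,\mathbf b'}(B,B')\leq3c\,m^{2m}\quad\mbox{for all patterns }\mathbf b,\mathbf b'.
\end{equation}

\medskip

\noindent\textbf{Choosing a transversal.} Identify $S^{m-1}$ radially with the boundary of the cube $[-N,N]^m$, where $N$ is a large integer. Let $M$ be the triangulation of this boundary whose simplices are the chains, in the coordinatewise order, of the vertices of its unit cubes. It is centrally symmetric, and each vertex lies in at most $m\cdot m!$ top simplices. Triangulate $\tY\times\tY$ in the same way, ordering the vertices of each cube by their colors.

For large $N$, the map $\xi\mapsto(\gamma(\xi),\gamma(-\xi))$ has a simplicial approximation $M\to\Pi(\cZ)$. We choose it at one vertex of each antipodal pair, and extend it by symmetry. Projecting to $Y$, we obtain a vertex $y(q)$ of $Y$ for each vertex $q$ of $M$, with the following property. For each simplex $\tau$ there is a pair $(B,B')\notin\cZ$ such that the vertices $y(q)$, $q\in\tau$, form a chain in $B$, and the vertices $y(-q)$, $q\in\tau$, form a chain in $B'$. Repetitions are allowed.

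Each $y(q)$ is a $k$-dimensional cube of $Q$. Independently for all $q$, let $v(q)$ be a uniformly random corner of this cube. A top simplex $\tau$ has $m$ vertices, and any $d+1$ of them receive a set $e(B,\mathbf b,\mathbf x)$, where $\mathbf b$ is a fixed pattern and $\mathbf x$ is uniform. Call the pair $\{\tau,-\tau\}$ \emph{bad} if $v$ is not injective on $\tau$ or on $-\tau$, or if some $d$-face in $v(\tau)$ and some $d$-face in $v(-\tau)$ form a pair in $\cC$. By (\ref{small}) and the bound ${m\choose d+1}^2\leq4^m\leq m^m$, this has probability at most
$$m^22^{-k}+m^m\cdot3c\,m^{2m}\leq4m^{-2m}.$$

Each of these events shares a random variable with at most $m^2\cdot m!$ events, itself included. The Lov\'asz Local Lemma \cite{EL} states that events of probability at most $\pi$, each independent of all but $D$ others, can be avoided simultaneously if ${\rm e}\pi(D+1)\leq1$. Since $4{\rm e}\,m^2\cdot m!\leq m^{2m}$ for $m\geq4$, we can fix $v$ so that no pair is bad. In particular, $v(\tau)$ and $v(-\tau)$ are disjoint for every $\tau$.

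\medskip

\noindent\textbf{The contradiction.} We finish with the join form of the van Kampen--Flores argument (see \cite{M}). For a simplex $\tau$ of $M$, let $A_\tau$ be the $d$-skeleton of the simplex on $v(\tau)$. It is a $(d-1)$-connected subcomplex of $H$. Hence the join $L_\tau=A_\tau*A_{-\tau}\subset H*H$ is $2d$-connected, and it grows with $\tau$. Since $\dim M=2d+1$, we can construct a cellular map $g:M\to H*H$ such that $g(\tau)\subset L_\tau$, and $g(-\xi)$ is obtained from $g(\xi)$ by exchanging the two factors. This is done by induction on dimension, extending over one simplex of each antipodal pair.

Define $\Psi:H*H\to\RR^{2d+1}$ by
$$\Psi\big((1-t)x\oplus tx'\big)=\big((1-t)f(x)-tf(x'),\,1-2t\big).$$
Exchanging the factors changes the sign of $\Psi$, and $\Psi$ vanishes exactly when $t=1/2$ and $f(x)=f(x')$. As $f$ is generic, $\Psi$ has no zero on the $2d$-skeleton of any $L_\tau$. So $\Phi=\Psi\circ g/|\Psi\circ g|$ is an odd map from the $2d$-skeleton of $M$ to $S^{2d}$.

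Let $e*e'$ be a $(2d+1)$-face of $L_\tau$. The degree of $\Psi/|\Psi|$ on its boundary has the same parity as the number of intersection points of $e$ and $e'$. This number is even, because $(e,e')\notin\cC$. For a top simplex $\tau$, the cellular chain $g(\tau)$ is a sum of such faces, so $\Phi$ has even degree on $\partial\tau$. Summing over the top simplices whose first coordinate is nonnegative, we find that $\Phi$ has even degree on the equator, which is a $2d$-sphere. By Borsuk's theorem, an odd map $S^{2d}\to S^{2d}$ has odd degree. This contradiction proves (\ref{claim}), and with it Theorems \ref{odd} and \ref{main}.\qed

\section{Concluding remarks}

By Theorem \ref{main} and (\ref{upper}), the best constant attainable by complexes of bounded degree lies between $2^{-O(d\log d)}$ and $2^{-2d-1}$. We have not determined it. Our argument loses superexponential factors in two places, the number of patterns and the degree of the triangulation $M$. For affine drawings, quasi-random objects inherit the constant of the complete one \cite{FPS,HNS}. It would be interesting to decide whether bounded-degree complexes can do so for continuous drawings when $d\geq2$.

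The proof uses $2d+2$ independent directions of expansion to bound the crossing number of a complex of dimension only $d$. We do not know whether the $d$-dimensional Ramanujan complexes themselves have quadratic crossing number. We expect that the same method gives bounded-degree versions of the $r$-fold van Kampen--Flores theorem when $r$ is a prime power.

\begin{thebibliography}{99}

\bibitem{DELLM} I. Dinur, S. Evra, R. Livne, A. Lubotzky, S. Mozes, Locally testable codes with constant rate, distance, and locality, \emph{Proc. STOC}, 2022.

\bibitem{DLV} I. Dinur, T.-C. Lin, T. Vidick, Expansion of high-dimensional cubical complexes with application to quantum locally testable codes, \emph{Proc. FOCS}, 2024.

\bibitem{EL} P. Erd\H{o}s, L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in \emph{Infinite and Finite Sets}, North-Holland, 1975, 609--627.

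\bibitem{EK} S. Evra, T. Kaufman, Bounded degree cosystolic expanders of every dimension, \emph{Proc. STOC}, 2016; arXiv:1510.00839.

\bibitem{FGLNP} J. Fox, M. Gromov, V. Lafforgue, A. Naor, J. Pach, Overlap properties of geometric expanders, \emph{J. Reine Angew. Math.} \textbf{671} (2012), 49--83.

\bibitem{FPS} J. Fox, J. Pach, A. Suk, Approximating the rectilinear crossing number, \emph{Proc. Graph Drawing}, 2016.

\bibitem{G} M. Gromov, Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry, \emph{Geom. Funct. Anal.} \textbf{20} (2010), 416--526.

\bibitem{Gu} A. Gundert, \emph{On Expansion and Spectral Properties of Simplicial Complexes}, PhD thesis, ETH Z\"urich, 2013.

\bibitem{HNS} A. Hubard, C. S. Ndiaye, O. Sol\'e-Pi, Crossing numbers of simplicial complexes, arXiv:2610.21017.

\bibitem{JL} B. W. Jordan, R. Livn\'e, The Ramanujan property for regular cubical complexes, \emph{Duke Math. J.} \textbf{105} (2000), 85--103.

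\bibitem{KKL} T. Kaufman, D. Kazhdan, A. Lubotzky, Isoperimetric inequalities for Ramanujan complexes and topological expanders, \emph{Geom. Funct. Anal.} \textbf{26} (2016), 250--287.

\bibitem{KM} P. Kolman, J. Matou\v{s}ek, Crossing number, pair-crossing number, and expansion, \emph{J. Combin. Theory Ser. B} \textbf{92} (2004), 99--113.

\bibitem{Lee} J. R. Lee, Separators in region intersection graphs, \emph{Proc. ITCS}, 2017.

\bibitem{L} F. T. Leighton, New lower bound techniques for VLSI, \emph{Math. Systems Theory} \textbf{17} (1984), 47--70.

\bibitem{M} J. Matou\v{s}ek, \emph{Using the Borsuk--Ulam Theorem}, Springer, 2003.

\bibitem{Mo} J. W. Moon, On the distribution of crossings in random complete graphs, \emph{J. Soc. Indust. Appl. Math.} \textbf{13} (1965), 506--510.

\bibitem{O1} OpenAI, The crossing number of complete graphs, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, Bounded-degree coboundary expanders in every dimension, preprint, 2026, github.com/openai/math.

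\bibitem{SS} M. Schaefer, D. \v{S}tefankovi\v{c}, Crossing numbers of complete graphs: the independent odd crossing number, arXiv:2611.21516.

\bibitem{WW} U. Wagner, P. Wild, Coboundary expansion, equivariant overlap, and crossing numbers of simplicial complexes, \emph{Israel J. Math.} \textbf{256} (2023), 675--717.

\bibitem{W} P. Wild, \emph{High-Dimensional Expansion and Crossing Numbers of Simplicial Complexes}, PhD thesis, Institute of Science and Technology Austria, 2022.

\end{thebibliography}

\end{document}
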